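\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\B}{{\mathsf B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\let\phi=\varphi
\allowdisplaybreaks

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}

\title{Rate of escape of arbitrary random walks on groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine how slowly a random walk on a finitely generated group can go to infinity, when nothing is assumed on its steps except that they generate the group. For $\Z^d$, $d\geq3$, this was Erickson's conjecture, and Kesten proved that no walk is slower than the simple one. We find the following: \\
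\phantom{} \qquad (i) on a transient virtually nilpotent group, every walk eventually stays above the barrier $\sqrt n\,(\ln n)^{-\gamma}$ if $\gamma>1/\kappa$, and some symmetric walk does not if $\gamma<1/\kappa$. Here $\kappa$ is the growth degree minus the two largest weights of the lower central series. Hence Kesten's theorem extends to such a group if and only if it is virtually abelian; \\
\phantom{} \qquad (ii) on a group which is not virtually nilpotent, every walk eventually stays above $c\sqrt{n/\ln\ln n}$, an order which is attained on the lamplighter group. This part uses the recent quantitative structure theorem for approximate groups.\\
The proofs rest on a distance built from the singular values of the generator of the walk.
\\[.3cm]\textbf{Keywords:} random walk on a group, rate of escape, future minimum, lower class, Dvoretzky--Erd\H{o}s test, nilpotent group, approximate group
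\\[.3cm]\textbf{AMS 2020 subject classifications:} 60B15, 60G50, 60F15, 20F69
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a finitely generated group with word length $|\cdot|$, and consider the random walk
\[
X_n=\xi_1\xi_2\cdots\xi_n
\]
with independent steps of law $\mu$. Our only assumption is that $\mu$ is {\it adapted}, that is, its support generates $G$ as a group. It need not be symmetric or have any moment. By a theorem of Varopoulos \cite{VSC}, all these walks are transient unless $G$ is finite or contains $\Z$ or $\Z^2$ with finite index. Apart from these exceptions we call $G$ {\it transient}. The {\it future minimum}
\[
M(n)=\min\{|X_m|;\ m\geq n\}
\]
then increases to infinity, and we ask for the slowest rate at which it can do so.

For the simple random walk on $\Z^d$, $d\geq3$, and $\psi$ decreasing to $0$, Dvoretzky and Erd\H{o}s \cite{DE} showed that
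\begin{equation}\label{eq:DE}
\frac{|X_n|}{\sqrt n\,\psi(n)}\to\infty\ \text{ a.s.}\qquad\Longleftrightarrow\qquad \int^\infty\psi(t)^{d-2}\,\frac{dt}t<\infty .
\end{equation}
Erickson conjectured that no genuinely $d$-dimensional walk escapes more slowly. Kesten \cite{K78} proved this in a strong form: convergence of the integral implies the left-hand side of \eqref{eq:DE} for every such walk. Estimates on the law of $X_n$ are not enough for this, since a walk with long jumps or with a drift may visit a ball very briefly.

On non-commutative groups, lower envelopes have been found for symmetric walks with bounded steps. Hebisch and Saloff-Coste \cite{HSC} extended \eqref{eq:DE} to groups of polynomial growth, with the growth degree $D$ in place of $d$. Revelle \cite{Rev} treated some wreath products and related solvable groups, and Amir and Blachar \cite{AB} treated lamplighter diagonal products. On general groups the known estimates concern symmetric walks at a fixed time, or expected occupation times \cite{LPSZ}. Lee and Peres \cite{LP}, following an argument of Erschler, proved that the simple random walk is at least diffusive, and $\IP(|X_n|\leq r)\leq Cr/\sqrt n$ by \cite{LPS}. Higher powers of $r/\sqrt n$ were obtained by Peres and Zheng for groups without Shalom's property $H_{\rm FD}$ (see the account in \cite{Hut}). Hutchcroft \cite{Hut} obtained higher powers, and also exponential bounds, under regularity assumptions on the spectral and isoperimetric profiles.

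\medskip

Our answer comes in two statements, both contained in the finer results of Section \ref{sec:res}. A virtually nilpotent group has weights $w_1\leq\dots\leq w_h$, whose definition is recalled there, and its growth degree is $D=w_1+\dots+w_h$. It is transient if and only if $h\geq3$, and we then put
\begin{equation}\label{eq:kappa}
\kappa=w_1+\dots+w_{h-2}=D-w_{h-1}-w_h .
\end{equation}

\begin{theo}\label{th:A}
Let $G$ be transient and virtually nilpotent. For every adapted $\mu$,
\[
\liminf_{n\to\infty}\ \frac{\ln\big(M(n)/\sqrt n\big)}{\ln\ln n}\ \geq\ -\frac1\kappa\qquad a.s.,
\]
and equality holds for some symmetric adapted $\mu$.
\end{theo}

For the simple random walk this lower limit is $-1/(D-2)$. So the analogue of Erickson's conjecture is false as soon as $G$ is not virtually abelian. For instance, the Heisenberg group has weights $(1,1,2)$. Its simple random walk escapes as on $\Z^4$, but by adding long jumps one can slow it down to the rate of $\Z^3$, and no further.

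\begin{theo}\label{th:B}
Assume that $G$ is not virtually nilpotent. For every adapted $\mu$ there is $c>0$ such that
\[
\liminf_{n\to\infty}\ \frac{M(n)}{\sqrt{n/\ln\ln n}}\ \geq\ c\qquad a.s.
\]
\end{theo}

This lower limit is finite for the simple random walk on the lamplighter group, so the order cannot be improved. Theorem \ref{th:B} takes as an input a quantitative form of the Breuillard--Green--Tao theorem, stated as \eqref{eq:Q} below. This input is well established for linear and for residually nilpotent groups, whereas for general groups it comes from the very recent preprint \cite{Q26}. Without it we still obtain the barriers $\sqrt n\,(\ln n)^{-\gamma}$, for all $\gamma>0$, on every group which is not virtually nilpotent. Theorem \ref{th:A} does not use approximate groups.

The main tool is a family of left-invariant pseudo-distances on $G$, one for each time scale $1/\lambda$. In the corresponding distance the walk moves by at most $\sqrt{2\lambda t}$ in time $t$, in mean square, whatever its drift and its tails. The size of the unit ball controls the Green function. Hitting probabilities are thereby reduced to a deterministic question on the growth of product sets. On $\Z^d$ this gives a short proof of Kesten's theorem.

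\medskip

Section \ref{sec:res} contains the precise statements, and Section \ref{sec:dist} the construction of the distance with its basic estimates. The bound for virtually nilpotent groups is proved in Section \ref{sec:up}, and the slow walk is built in Section \ref{sec:low}. The remaining groups are treated in Section \ref{sec:other}.

\section{Main results}\label{sec:res}

Fix a finite symmetric generating set $S$ of $G$, and let $\B(r)=\{g;\ |g|\leq r\}$. The cardinality of a set $E$ is $\#E$. The letters $c,C$ denote positive constants which may change from line to line, and which may depend on $G$, $S$ and $\mu$. We will estimate
\[
H(n,r)=\IP\big(|X_t|\leq r\text{ for some }t\in[n,2n]\big),
\]
and then use
\begin{equation}\label{eq:dyadic}
\IP(M(n)\leq r)\leq\sum_{i\geq0}H(2^in,r).
\end{equation}

\subsection{Results for virtually nilpotent groups}

Such a group has a torsion-free nilpotent normal subgroup $\Gamma$ of finite index. Let $\gamma_1\Gamma\supset\gamma_2\Gamma\supset\cdots$ be its lower central series. The {\it weights} $w_1\leq\dots\leq w_h$ form the list in which each integer $w\geq1$ is repeated as many times as the torsion-free rank of $\gamma_w\Gamma/\gamma_{w+1}\Gamma$. They do not depend on the choice of $\Gamma$. In this subsection $h\geq3$, and $\kappa$ is given by \eqref{eq:kappa}.

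\begin{theo}\label{th:up}
For every adapted $\mu$ there is $C$ such that, for all $n\geq1$ and $r\geq1$,
\begin{equation}\label{eq:up1}
\IP(M(n)\leq r)\leq C\Big(\frac r{\sqrt n}\Big)^{\kappa}.
\end{equation}
For every positive non-increasing function $\psi$,
\begin{equation}\label{eq:up2}
\int^\infty\psi(t)^\kappa\,\frac{dt}t<\infty\quad\Longrightarrow\quad\frac{M(n)}{\sqrt n\,\psi(n)}\to\infty\quad a.s.
\end{equation}
\end{theo}

\begin{theo}\label{th:low}
There exist a symmetric adapted $\mu$, with finite moments of all orders less than $2$, and a constant $C$ such that, almost surely,
\begin{equation}\label{eq:low}
|X_n|\leq C\sqrt n\,\Big(\frac{\ln\ln n}{\ln n}\Big)^{1/\kappa}\quad\text{for infinitely many }n.
\end{equation}
\end{theo}

Theorem \ref{th:A} follows from \eqref{eq:low} and from \eqref{eq:up2} with $\psi(t)=(\ln t)^{-\gamma}$, $\gamma>1/\kappa$. A power of $\ln\ln n$ remains between \eqref{eq:up2} and \eqref{eq:low}, and we do not claim that the integral condition is necessary in general. It is necessary when $\kappa=D-2$, that is, when all weights equal $1$. Comparing with the test of \cite{HSC}, we get:

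\begin{cor}
Let $G$ have polynomial growth of degree $D\geq3$. If $G$ is virtually abelian, then for every $\psi$ decreasing to $0$, the almost sure convergence $|X_n|/(\sqrt n\,\psi(n))\to\infty$ holds for all adapted walks as soon as it holds for the simple one. Otherwise this fails for $\psi(t)=(\ln t)^{-\gamma}$ with $1/(D-2)<\gamma<1/\kappa$.
\end{cor}

The slowdown cannot be seen at a fixed time, since every symmetric adapted walk satisfies $\IP(|X_n|\leq r)\leq C(r/\sqrt n)^D$ for $r\geq1$, see \cite{VSC}.

\subsection{Results for the other groups}

A {\it $K$-approximate subgroup} of $G$ is a finite symmetric set $A\ni\id$ such that $A^2$ is covered by at most $K$ left translates of $A$. Let $I(K)$ be the least integer such that every $K$-approximate subgroup of $G$ is covered by $I(K)$ left cosets of some virtually nilpotent subgroup. Breuillard, Green and Tao \cite[Theorem 1.6]{BGT} proved that
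\begin{equation}\label{eq:BGT}
I(K)<\infty\qquad\text{for all }K\geq2.
\end{equation}
The quantitative form that we need is the existence of $\nu=\nu(G)\in(0,\infty)$ such that
\begin{equation}\label{eq:Q}
I(K)\leq\exp(K^\nu)\qquad\text{for all }K\geq2. \tag{Q}
\end{equation}
Since finite-by-nilpotent groups are virtually nilpotent, \eqref{eq:Q} holds for residually nilpotent groups by \cite[Theorem 1.2]{Toi}, and for linear groups by \cite[Theorem 1.2]{EMPS}. For arbitrary groups, the preprint \cite{Q26} gives the structure theorem with quasipolynomial bounds, $I(K)\leq\exp((C\ln K)^C)$, which is much more than \eqref{eq:Q}. Such bounds have also been announced by Jing and Tran \cite{JT}. We do not reprove them, and we keep \eqref{eq:Q} visible in the statement.

\begin{theo}\label{th:other}
Assume that $G$ is not virtually nilpotent, and let $\mu$ be adapted.

(i) For every $d\geq1$ there is $C$ such that, for all $n\geq1$ and $r\geq1$,
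\begin{equation}\label{eq:o1}
\IP(M(n)\leq r)\leq C\Big(\frac r{\sqrt n}\Big)^d .
\end{equation}
Moreover $M(n)(\ln n)^\gamma/\sqrt n\to\infty$ a.s., for every $\gamma>0$.

(ii) Under \eqref{eq:Q}, for every $q\geq1$ there are $c,C$ such that, for all $n\geq2$ and $r\geq1$,
\begin{equation}\label{eq:o2}
\IP(M(n)\leq r)\leq Ce^{-cn/r^2}+C(\ln n)^{-q}.
\end{equation}
Moreover there is $c>0$ such that, a.s., $M(n)\geq c\sqrt{n/\ln\ln n}$ for all large $n$.
\end{theo}

Theorem \ref{th:B} is the last assertion. For its sharpness, consider the simple random walk on $(\Z/2\Z)\wr\Z$ and the position $Y_n\in\Z$ of the lamplighter. Then $|X_n|\leq C(1+\max_{t\leq n}|Y_t|)$, which is $O(\sqrt{n/\ln\ln n})$ along a subsequence by Chung's law of the iterated logarithm \cite{Chung}; see also \cite{Rev}.

\section{Spectral distance}\label{sec:dist}

In this section $G$ is any finitely generated group and $\mu$ any adapted law.

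\subsection{Construction}

Let $\pi(g)f(x)=f(xg)$ be the regular representation on $\ell^2(G)$. The von Neumann algebra generated by the $\pi(g)$ carries the trace $\tr T=\langle T\mathbf 1_\id,\mathbf 1_\id\rangle$. We write $\|T\|$ for the operator norm, $|T|=(T^*T)^{1/2}$, and $\|T\|_k=(\tr|T|^k)^{1/k}=\|T^*\|_k$. We use the standard inequalities (see e.g. \cite{FK})
\[
|\tr T|\leq\|T\|_1,\qquad\|T'TT''\|_1\leq\|T'\|\,\|T\|_1\,\|T''\|,\qquad\|T^k\|_1\leq\|T\|_k^k,
\]
and the Plancherel identity $\sum_g|\tr(\pi(g)T)|^2=\|T\|_2^2$. We also use that if $p,p'$ are projections in the algebra with $\tr p'>\tr p$, then the range of $p'$ and the kernel of $p$ have a common non-zero vector.

The transition operator $P=\sum_g\mu(g)\pi(g)$ is a contraction, and
\begin{equation}\label{eq:law}
P^t=\E\,\pi(X_t),\qquad\IP(X_t=g)=\tr\big(\pi(g^{-1})P^t\big).
\end{equation}
For $\lambda>0$ define
\[
p_\lambda=\mathbf 1_{[0,\lambda]}\big(|1-P|\big),\qquad N(\lambda)=\tr p_\lambda .
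\]
Note that $N(\lambda)=1$ for $\lambda\geq2$. When $N(\lambda)>0$, the function $\zeta=p_\lambda\mathbf 1_\id/\sqrt{N(\lambda)}$ is real, has norm $1$ and satisfies $\|(1-P)\zeta\|\leq\lambda$. Omitting $\lambda$ from the notation, we set
\[
\phi(g)=\langle\pi(g)\zeta,\zeta\rangle,\qquad\rho(g)=\|\pi(g)\zeta-\zeta\|,\qquad U(\delta)=\{g;\ \rho(g)\leq\delta\}.
\]
Then $\phi$ is real and positive definite, $\rho^2=2-2\phi$, and
\[
\rho(\id)=0,\qquad\rho(g^{-1})=\rho(g),\qquad\rho(gg')\leq\rho(g)+\rho(g').
\]
For symmetric $\mu$ this is the spectral embedding used by Lyons and Oveis Gharan \cite{LO}. The idea of measuring the displacement with an almost invariant vector is that of \cite{LP}.

\begin{prop}\label{prop:rho}
There is $C_0\geq1$ such that, for every $\lambda$ with $N(\lambda)>0$:

(i) $\E[\rho(X_t)^2]\leq2\lambda t$ for all $t\geq0$;

(ii) $\rho(g)\leq C_0\sqrt\lambda\,|g|$ for all $g\in G$;

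(iii) $\sum_g\phi(g)^2=1/N(\lambda)$, and $\#U(1)\leq4/N(\lambda)$.
\end{prop}

\begin{proof}
By \eqref{eq:law},
\[
\E[\rho(X_t)^2]=2\langle(1-P^t)\zeta,\zeta\rangle=2\sum_{s<t}\langle P^s(1-P)\zeta,\zeta\rangle\leq2\lambda t.
\]
For $t=1$ this gives $\rho(g)^2\leq2\lambda/\mu(g)$ on the support of $\mu$. Each element of $S$ is a fixed word in elements of the support and their inverses, so (ii) follows by subadditivity. Finally $\phi(g)=\tr(\pi(g)p_\lambda)/N(\lambda)$, so the first claim in (iii) is the Plancherel identity. The second one holds because $\phi\geq1/2$ on $U(1)$.
\end{proof}

\subsection{Duration of a visit}

A visit to a set may be brief, but the walk then remains for a while in a $\rho$-neighbourhood of that set.

\begin{lem}\label{lem:visit}
Let $N(\lambda)>0$, $\delta\in(0,1]$ and $n\geq1/(4\lambda)$. For every $r\geq0$,
\[
H(n,r)\leq\frac{8\lambda}{\delta^2}\sum_{t=n}^{3n}\IP\big(X_t\in\B(r)U(\delta)\big).
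\]
\end{lem}

\begin{proof}
Let $\sigma$ be the first time $t\geq n$ with $X_t\in\B(r)$. There are at least $\delta^2/(4\lambda)$ integers $s$ in $[0,\delta^2/(4\lambda)]$, and all are at most $n$. For each of them, $\IP(X_s\in U(\delta))\geq1/2$ by Proposition \ref{prop:rho}(i) and Markov's inequality. By the strong Markov property, given $\sigma\leq2n$, the expected time spent in $X_\sigma U(\delta)$ during $[n,3n]$ is at least $\delta^2/(8\lambda)$.
\end{proof}

\subsection{Estimates for time averages}

For an integer $\ell\geq1$ let $V=\ell^{-1}\sum_{t=0}^{\ell-1}P^t$. Then $V^k=\E P^\tau$, where $\tau$ is a sum of $k$ independent variables, uniform on $\{0,\dots,\ell-1\}$ and independent of the walk. For every $f$ we have $\lambda\|(1-p_\lambda)f\|\leq\|(1-P)f\|$. Since $(1-P)V=(1-P^\ell)/\ell$, it follows that
\begin{equation}\label{eq:V}
\|(1-p_\lambda)V\|\leq\frac2{\ell\lambda}.
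\end{equation}
We draw two consequences. The first will serve for virtually nilpotent groups.

\begin{prop}\label{prop:green}
For every integer $k\geq2$ there is $C$ with the following property. For each $n\geq1$ there exists $\lambda\in[1/(2n),2]$ such that $N(\lambda)>0$ and
\[
\sup_{g\in G}\ \sum_{t=n}^{3n}\IP(X_t=g)\leq Cn\,(n\lambda)^{1-k}N(\lambda).
\]
\end{prop}

\begin{proof}
Take $\ell=4n$. For $n\leq t\leq3n$ we have $\IP(\tau=t)=\binom{t+k-1}{k-1}\ell^{-k}\geq c/n$. Hence the sum to be bounded is at most
\[
Cn\,\IP(X_\tau=g)=Cn\tr\big(\pi(g^{-1})V^k\big)\leq Cn\|V^k\|_1\leq Cn\tr|V^*|^k .
\]
Let $\theta\in(0,1]$ and $\lambda=1/(2n\theta)$. By \eqref{eq:V}, $\|V^*f\|\leq\theta\|f\|$ on the kernel of $p_\lambda$. On the other hand $\|V^*f\|>\theta\|f\|$ for $f\neq0$ in the range of $\mathbf 1_{(\theta,\infty)}(|V^*|)$. The latter projection therefore has trace at most $N(1/(2n\theta))$, and
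\[
\tr|V^*|^k\leq k\int_0^1\theta^{k-1}N\Big(\frac1{2n\theta}\Big)d\theta\leq k\sup_{\lambda\geq1/(2n)}(2n\lambda)^{1-k}N(\lambda).
\]
As $N=1$ on $[2,\infty)$, the supremum is positive and may be restricted to $\lambda\leq2$. Choose $\lambda$ achieving at least half of it.
\end{proof}

The second consequence will serve when the sets $U(\delta)$ grow fast with $\delta$.

\begin{prop}\label{prop:fast}
Let $\lambda,\eta\in(0,1]$ with $N(\lambda)>0$, and let $k\geq1$ be an integer. Assume that
\[
\#U(\eta)\leq e^{-k}\,\#U(1),\qquad n\geq7k/\lambda,\qquad\B(r)\subset U(\eta/4).
\]
Then $H(n,r)\leq C\lambda n\,\eta^{-2}e^{-k/2}$, with a numerical constant $C$.
\end{prop}

\begin{proof}
Write $N=N(\lambda)$ and take $\ell=\lceil2e/\lambda\rceil\leq7/\lambda$, so that $\tau\leq n$. By \eqref{eq:V}, the operator $W=(1-p_\lambda)V$ has norm at most $1/e$. Since
\[
V^k-W^k=\sum_{i=0}^{k-1}W^i\,p_\lambda\,V^{k-i},
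\]
we have $\|V^k-W^k\|_1\leq2N$.

With $m=\lceil4k/\eta^2\rceil\leq5k/\eta^2$, consider the function
\[
\Phi=\phi^2\Big(\frac{1+\phi}2\Big)^m=\phi^2\Big(1-\frac{\rho^2}4\Big)^m .
\]
It takes values in $[0,1]$, and it is positive definite as a product of such functions. Splitting the sum according to whether $g\in U(\eta)$, we get from Proposition \ref{prop:rho}(iii)
\[
\sum_g\Phi(g)\leq\#U(\eta)+e^{-m\eta^2/4}/N\leq5e^{-k}/N .
\]
Thus $T=\sum_g\Phi(g)\pi(g^{-1})$ is a positive operator with $\|T\|\leq5e^{-k}/N$ and $\|T\|_1=\tr T=1$. For every $t\geq0$,
\[
\E\,\Phi(X_{t+\tau})=\tr(TP^tV^k)\leq\|T\|_1\|W\|^k+\|T\|\,\|V^k-W^k\|_1\leq11e^{-k}.
\]
On $U(\eta/2)$ we have $\Phi\geq\frac14(1-\eta^2/16)^m\geq\frac14e^{-k/2}$. Using $\tau\leq n$, we obtain
\[
\sum_{t=n}^{3n}\IP\big(X_t\in U(\eta/2)\big)\leq\sum_{t=0}^{3n}\IP\big(X_{t+\tau}\in U(\eta/2)\big)\leq176\,n\,e^{-k/2}.
\]
Since $\B(r)U(\eta/4)\subset U(\eta/2)$, Lemma \ref{lem:visit} with $\delta=\eta/4$ concludes.
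\end{proof}

\begin{rem}[The abelian case]
On $\Z^d$, $p_\lambda$ is the Fourier projection on the set $\{|1-\widehat\mu|\leq\lambda\}$, and $N(\lambda)$ is the measure of this set. Taking the modulus of $1-\widehat\mu$, rather than its real part, stretches the sets $U(\delta)$ along the drift which the walk has at the time scale $1/\lambda$. This is why no centering is needed.
\end{rem}

\section{Proof of Theorem \ref{th:up}}\label{sec:up}

\subsection{Coordinates}

We recall the classical facts on Mal'cev coordinates and on balls, see \cite{CG,Gui}. There are $a_1,\dots,a_h\in\Gamma$ such that each $x\in\Gamma$ is uniquely written $x=a_1^{x_1}\cdots a_h^{x_h}$ with $x_i\in\Z$, and such that the following holds.
\begin{itemize}
\item[(N1)] The set $\Gamma_i=\{x;\ x_1=\dots=x_{i-1}=0\}$ is a normal subgroup of $\Gamma$, and $\Gamma_i/\Gamma_{i+1}$ is central in $\Gamma/\Gamma_{i+1}$. The map $x\mapsto x_i$ is a homomorphism on $\Gamma_i$ with kernel $\Gamma_{i+1}$. For each $w$, the subgroup $\Gamma_{(w)}=\{x;\ x_i=0\text{ whenever }w_i<w\}$ is characteristic in $\Gamma$.
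\item[(N2)] The quantity $(xy^{\pm1})_i-(x_i\pm y_i)$ is a polynomial in the $x_j,y_j$ with $j<i$, which vanishes for $y=\id$. Its degree is at most $w_i$ when $x_j$ and $y_j$ are given degree $w_j$.
\item[(N3)] For $r\geq1$, the box $\Pi(r)=\{x\in\Gamma;\ |x_i|\leq r^{w_i}\text{ for all }i\}$ satisfies $\Pi(r)\subset\B(Cr)$ and $\B(r)\cap\Gamma\subset\Pi(Cr)$.
\end{itemize}
By (N3), $\#\B(r)$ is comparable to $r^D$. Taking a maximal separated set, we see that for $1\leq r\leq R$,
\begin{equation}\label{eq:cover}
\B(R)\text{ is covered by at most }C(R/r)^D\text{ left translates of }\B(r).
\end{equation}
By (N2), there is $C_1\geq1$ such that, for $R\geq1$, $m\geq1$ and $x\in\Pi(R)$,
\begin{equation}\label{eq:mult}
|y_i|\leq R^{w_i}/m\ \text{ for all }i\quad\Longrightarrow\quad|(xy^{\pm1})_i-x_i|\leq C_1R^{w_i}/m\ \text{ for all }i.
\end{equation}

\subsection{Volume of a thickened ball}

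The exponent $\kappa$ comes from the next estimate. In the Euclidean space of dimension $h$, the $\delta$-neighbourhood of a box with sides $\eps^{w_i}$ has volume of order $\prod_i(\eps^{w_i}+\delta)$. For $\delta=\eps^{w_{h-1}}$ this is of order $\delta^2\eps^\kappa$. We show that $\rho$-neighbourhoods of balls obey the same bound, relative to $U(1)$, whatever the shape of the sets $U(\delta)$. This is an inequality of Brunn--Minkowski type; see \cite{Poz} for the continuous inequality in nilpotent groups, and \cite[Section 4.7]{TT} for related lower bounds on product sets.

\begin{prop}\label{prop:vol}
Let $N(\lambda)>0$, $R=1/(C_0\sqrt\lambda)$, $r\geq1$ and $\eps=r/R$. There exists $\delta\in(0,1]$ such that
\[
\#\big(\B(r)U(\delta)\big)\leq C\,\delta^2\,(\eps^\kappa+\eps^D)\,\#U(1),
\]
where $C$ depends only on $G$ and $S$.
\end{prop}

\begin{proof}
Recall that $\rho(g)\leq|g|/R$. By (N3) there is $C_2\geq1$ such that $\B(r)$ is covered by $[G:\Gamma]$ left translates of $\Pi(r')$, where $r'=C_2r$. Let $R'=c_1R$, with a constant $c_1\in(0,1)$ to be fixed in the second step.

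Suppose first that $r'\geq R'$, so that $\eps\geq c_1/C_2$. Then $\B(r)$ is covered by $C\eps^D$ left translates of $\B(R/2)\subset U(1/2)$. Indeed, this is clear if $R/2\geq r$, it is \eqref{eq:cover} if $1\leq R/2<r$, and it follows from $\#\B(r)\leq Cr^D$ if $R<2$. The claim then holds with $\delta=1/2$.

From now on $1\leq r'<R'$. We put
\[
\eps'=r'/R',\qquad m=\lceil\eps'^{\,-w_{h-1}}\rceil,\qquad\delta=c_1/m,\qquad m_i=\min(m,R'^{\,w_i}),
\]
and
\[
\ell_i=\lfloor R'^{\,w_i}/m\rfloor+1,\qquad Q=\{q\in\Gamma;\ 0\leq q_i<\ell_i\text{ for all }i\},\qquad U=U(2\delta)\cap\Gamma .
\]
Note that $\ell_i\geq R'^{\,w_i}/m_i$, and that $q_i\leq R'^{\,w_i}/m$ for $q\in Q$.

\medskip

$\bullet$ {\it First step}: $\Pi(r')$ is covered by $C\prod_i(1+m_i\eps'^{\,w_i})$ left translates of $Q$.

Let $x\in\Pi(r')$. By (N2) we can choose $q_1,q_2,\dots,q_h$ in turn, so that $q\in Q$ and $y=xq^{-1}$ has $y_i\in\ell_i\Z$ for all $i$. By \eqref{eq:mult}, $|y_i|\leq r'^{\,w_i}+C_1R'^{\,w_i}/m$. This leaves at most $1+2m_i\eps'^{\,w_i}+2C_1$ possible values for $y_i$, and $x\in yQ$.

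\medskip

$\bullet$ {\it Second step}: $\#(QU)\prod_im_i\leq\#U(1)$.

By \eqref{eq:mult} and induction, a product of at most $m/C_1$ elements of $Q\cup Q^{-1}$ lies in $\Pi(R')$. Also $Q\subset\Pi(R')$. We cut a longer product into blocks of $\max(1,\lfloor m/C_1\rfloor)$ factors and use (N3). This gives $C_3$, independent of $c_1$, such that all elements of $\Pi(R')$ and all products of at most $6m$ elements of $Q\cup Q^{-1}$ have length at most $C_3R'$. They therefore satisfy $\rho\leq C_3c_1$. We fix $c_1$ by
\[
(2C_3+16)\,c_1=1/h .
\]
Let $E=QU$, and define two finite symmetric subsets of $\Z$ containing $0$,
\[
Z_i=\{g_i;\ g\in E^{-1}E\cap\Gamma_i\},\qquad F_i=\{g_i;\ g\in U(1/h)\cap\Gamma_i\}.
\]
Inside each coset of $\Gamma_i$, the set $E$ meets at most $\#Z_i$ cosets of $\Gamma_{i+1}$. Hence $\#E\leq\prod_i\#Z_i$. Next, choose one element of $U(1/h)\cap\Gamma_i$ for each value in $F_i$. The products $g^{(1)}\cdots g^{(h)}$ of chosen elements lie in $U(1)$. They are distinct, as one sees by cancelling the factors before the first one which differs. Hence $\prod_i\#F_i\leq\#U(1)$, and it remains to prove that
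\begin{equation}\label{eq:slice}
\#F_i\geq m_i\,\#Z_i .
\end{equation}
If $Z_i=\{0\}$, this follows from $a_i^k\in\Pi(R')\subset U(1/h)$ for $0\leq k\leq R'^{\,w_i}$.

Assume that $z^*=\max Z_i\geq1$. An element of $E^{-1}E\cap\Gamma_i$ has the form $uqu'$, with $u,u'\in U$ and $q\in Q^{-1}Q$. By (N1), conjugation by $u$ keeps it in $\Gamma_i$ and does not change its $i$-th coordinate. So each $z\in Z_i$ is the $i$-th coordinate of an element $q(z)v(z)\in\Gamma_i$, where $q(z)\in Q^{-1}Q$ and $v(z)\in U(4\delta)\cap\Gamma$.

Write $q=q(z^*)$ and $v=v(z^*)$. As $qv$ is central modulo $\Gamma_{i+1}$, the elements $q$ and $v$ commute modulo $\Gamma_{i+1}$. Thus $q^{3k}v^{3k}$ is congruent to $(qv)^{3k}$. For $z\in Z_i$ and $0\leq k\leq m$, the element
\[
g=q(z)\,v(z)\,q^{3k}v^{3k}
\]
therefore belongs to $\Gamma_i$, with $g_i=z+3kz^*$ and
\[
\rho(g)\leq2C_3c_1+4\delta+12m\delta\leq1/h .
\]
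These $(m+1)\#Z_i$ values of $g_i$ are distinct, since $Z_i\subset[-z^*,z^*]$. This proves \eqref{eq:slice}.

\medskip

$\bullet$ {\it Final step}: Choosing a point of $U(\delta)$ in each coset of $\Gamma$ that it meets, we cover $U(\delta)$ by at most $[G:\Gamma]$ right translates of $U$. The first two steps then give
\[
\frac{\#(\B(r)U(\delta))}{\#U(1)}\leq C\prod_{i=1}^h\Big(\frac1{m_i}+\eps'^{\,w_i}\Big)\leq C\prod_{i=1}^h\Big(\frac1m+2\eps'^{\,w_i}\Big),
\]
where we used $1/R'\leq\eps'$. By the choice of $m$, we have $1/m\leq\eps'^{\,w_i}$ for $i\leq h-2$, and $\eps'^{\,w_i}\leq2/m$ for $i\geq h-1$. So the product is at most $C\eps'^{\,\kappa}m^{-2}\leq C\eps^\kappa\delta^2$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of \eqref{eq:up1}]
We may assume $1\leq r\leq\sqrt n$. Fix an integer $k\geq2+D/2$. Take $\lambda$ from Proposition \ref{prop:green}, and then $\delta$ from Proposition \ref{prop:vol}. Here $\eps=C_0\sqrt{n\lambda}\cdot r/\sqrt n$ and $n\lambda\geq1/2$, so that
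\[
\eps^\kappa+\eps^D\leq C(n\lambda)^{D/2}(r/\sqrt n)^\kappa .
\]
Lemma \ref{lem:visit} and the bound $N(\lambda)\,\#U(1)\leq4$ yield
\begin{align*}
H(n,r)&\leq\frac{8\lambda}{\delta^2}\times Cn(n\lambda)^{1-k}N(\lambda)\times\#\big(\B(r)U(\delta)\big)\\
&\leq C(n\lambda)^{2-k+D/2}\Big(\frac r{\sqrt n}\Big)^\kappa\ \leq\ C\Big(\frac r{\sqrt n}\Big)^\kappa .
\end{align*}
Since $\kappa\geq1$, the series in \eqref{eq:dyadic} is bounded by a convergent geometric one, and \eqref{eq:up1} follows.
\end{proof}

\begin{proof}[Proof of \eqref{eq:up2}]
Let $A>0$. By \eqref{eq:up1},
\[
\sum_i\IP\big(M(2^i)\leq A\,2^{(i+1)/2}\psi(2^i)\big)\leq C\sum_i\big(A\psi(2^i)+2^{-i/2}\big)^\kappa<\infty .
\]
By the Borel--Cantelli lemma, a.s. for all large $i$ and $2^i\leq n<2^{i+1}$, we have $M(n)\geq M(2^i)>A\sqrt n\,\psi(n)$. Now let $A\to\infty$ along the integers.
\end{proof}

\section{Proof of Theorem \ref{th:low}}\label{sec:low}

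We add to the simple random walk long jumps along $a_{h-1}$ and $a_h$. On a sparse sequence of time scales, they make the last two coordinates move like a planar random walk, while the typical distance from the origin keeps the same order. Walks driven by powers of generators, and their study through Dirichlet forms, appear in \cite{SZ} for regular power laws.

\subsection*{Choice of the step law}

Let $\beta=w_h+1$, $R_0=1$, and for $j\geq1$ and $i\in\{h-1,h\}$,
\[
R_j=(j!)^\beta,\qquad\alpha_j=R_{j-1}^{-2},\qquad L_{i,j}=R_j^{w_i-1}R_{j-1}=R_j^{w_i}j^{-\beta}.
\]
Thus
\begin{equation}\label{eq:aL}
\alpha_jL_{i,j}^2=R_j^{2w_i-2},\qquad\alpha_jR_j^2=j^{2\beta}.
\end{equation}
Let $J$ be the set, possibly empty, of those $i\in\{h-1,h\}$ with $w_i\geq2$. To define $\mu$, put mass $c_2$ on each element of $S$. Add mass $c_2\alpha_j$ on each of $a_i^{L_{i,j}}$ and $a_i^{-L_{i,j}}$, for $i\in J$ and $j\geq1$, and put the remaining mass on $\id$. We take $c_2>0$ so small that $\mu(\id)\geq1/2$.

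This law is symmetric and adapted. Since $|a_i^{L_{i,j}}|\leq CR_j$ by (N3), it has moments of all orders less than $2$. The operator $P$ is self-adjoint with $0\leq P\leq1$, and its Dirichlet form is
\[
\mathcal E(f)=\langle(1-P)f,f\rangle=\frac12\sum_g\mu(g)\|\pi(g)f-f\|^2 .
\]

\subsection*{Two estimates}

\begin{lem}\label{lem:conf}
There is $C_4\geq1$ such that, for $j\geq1$, $1\leq r\leq R_j$ and $t\geq1$,
\[
\IP(|X_t|\leq C_4r)\geq\Big(1-C_4R_j^{-2}(R_j/r)^{2w_h}\Big)_+^t .
\]
\end{lem}

\begin{proof}
For $x\in\Gamma$ let $f(x)=\prod_l(1-|x_l|/r^{w_l})_+$. Fix a set $\Sigma\ni\id$ of representatives of the cosets of $\Gamma$, and extend $f$ to $G$ by $f(x\sigma)=f(x)$ for $\sigma\in\Sigma$. Then $\|f\|^2\geq cr^D$, and $f$ vanishes outside $\B(Cr)$.

For $x\in\Pi(r)$, (N2) gives $|(xa_i^{\pm1})_l-x_l|\leq Cr^{w_l-w_i}$, hence $|f(xa_i^{\pm1})-f(x)|\leq Cr^{-w_i}$. Since $f(xa_i)\neq f(x)$ only when $x$ or $xa_i$ is in $\Pi(r)$, the norm in $\ell^2(\Gamma)$ of $f(\cdot\,a_i)-f$ is at most $Cr^{D/2-w_i}$. By the triangle inequality, that of $f(\cdot\,y)-f$ is at most $C_y\,r^{D/2-w}$ for each fixed $y\in\Gamma_{(w)}$.

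For $g\in G$ and $\sigma\in\Sigma$, write $\sigma g=y\sigma'$ with $y\in\Gamma$ and $\sigma'\in\Sigma$, so that $f(x\sigma g)=f(xy)$. When $g=a_i$, we have $y=\sigma a_i\sigma^{-1}\in\Gamma_{(w_i)}$ by (N1). Therefore
\[
\|\pi(s)f-f\|\leq Cr^{-1}\|f\|\quad(s\in S),\qquad\|\pi(a_i^L)f-f\|\leq C|L|\,r^{-w_i}\|f\|\quad(L\in\Z).
\]
We use the last bound for the jumps of index $j'\leq j$, and the trivial bound $2\|f\|$ for the others. By \eqref{eq:aL},
\[
\frac{\mathcal E(f)}{\|f\|^2}\leq C\Big(r^{-2}+\sum_{i\in J}\sum_{j'\leq j}\frac{R_{j'}^{2w_i-2}}{r^{2w_i}}+\sum_{j'>j}\alpha_{j'}\Big)\leq CR_j^{-2}(R_j/r)^{2w_h},
\]
where the sum over $j'\leq j$ is comparable to its last term because $w_i\geq2$. Finally, by \eqref{eq:law} and Jensen's inequality for the spectral measure of $f$,
\[
\IP(|X_t|\leq Cr)\geq\frac{\E\langle\pi(X_t)f,f\rangle}{\|f\|^2}=\frac{\langle P^tf,f\rangle}{\|f\|^2}\geq\Big(1-\frac{\mathcal E(f)}{\|f\|^2}\Big)^t .\qedhere
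\]
\end{proof}

\begin{lem}\label{lem:hit}
Let $r_j=R_j\,j^{-1/\kappa}$. For all large $j$,
\[
H(R_j^2,r_j)\geq\frac c{j\ln j}.
\]
\end{lem}

\begin{proof}
Write $n=R_j^2$, $r=r_j$ and $\eps=r/R_j\in[1/j,1]$. By the strong Markov property at the first visit to $\B(r)$ from time $n$ on,
\begin{equation}\label{eq:ratio}
\sum_{t=n}^{2n}\IP(|X_t|\leq r)\leq H(n,r)\sum_{t=0}^n\IP(|X_t|\leq2r).
\end{equation}

{\it The sum on the left.} By Lemma \ref{lem:conf}, $\IP(|X_s|\leq C_4R_j)\geq c$ for $s\leq n$. Using \eqref{eq:cover}, partition $\B(C_4R_j)$ into at most $C\eps^{-D}$ cells, each contained in a left translate of $\B(r/2)$. By symmetry, $X_{2s}$ has the law of $X_s^{-1}X_s'$, with $X'$ an independent copy of $X$. By the Cauchy--Schwarz inequality, $X_s$ and $X_s'$ fall in the same cell with probability at least $c\eps^D$. So $\IP(|X_{2s}|\leq r)\geq c\eps^D$, and the left-hand side of \eqref{eq:ratio} is at least $cn\eps^D$.

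\medskip

{\it The sum on the right.} Put $b_i=a_i^{L_{i,j}}$ for $i\in\{h-1,h\}$, and
\[
\Delta=\sum_{i=h-1}^h\big(2-\pi(b_i)-\pi(b_i^{-1})\big).
\]
We have $\alpha_j\|\pi(b_i)f-f\|^2\leq C\mathcal E(f)$ for all $f$. If $i\in J$, this is clear from the definition of $\mu$. If $w_i=1$, then by \eqref{eq:aL} the left-hand side is at most $\|\pi(a_i)f-f\|^2\leq C\mathcal E(f)$. Hence $\alpha_j\Delta\leq C(1-P)$. By the functional calculus, and because inversion reverses the order of positive operators,
\[
\sum_{t=0}^nP^t\leq3\Big(\frac1n+1-P\Big)^{-1}\leq C\Big(\frac1n+\alpha_j\Delta\Big)^{-1}.
\]
As $a_h$ is central in $\Gamma$, the elements $b_{h-1},b_h$ are a basis of a subgroup $\Lambda\simeq\Z^2$, and $-\Delta$ generates the continuous-time simple random walk on $\Lambda$. Its transition probabilities at time $s$ are at most $C/(1+s)$. So the last inverse equals $\sum_{y\in\Lambda}u(y)\pi(y)$, where
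\[
0\leq u(y)\leq\int_0^\infty\frac{Ce^{-s/n}}{1+\alpha_js}\,ds\leq\frac{C\ln(2+n\alpha_j)}{\alpha_j}\leq\frac{C\ln j}{\alpha_j}.
\]
Moreover $r^{w_i}/L_{i,j}=\eps^{w_i}j^\beta\geq1$, so that by (N3) and \eqref{eq:aL},
\[
\#\big(\Lambda\cap\B(6r)\big)\leq C\eps^{w_{h-1}+w_h}j^{2\beta}=C\eps^{D-\kappa}\,n\alpha_j .
\]
We test the operator inequality on $f=\mathbf 1_{\B(3r)}$. We have $\langle P^tf,f\rangle\geq\#\B(r)\,\IP(|X_t|\leq2r)$. Also $\langle\pi(y)f,f\rangle$ is at most $\#\B(3r)$, and vanishes for $|y|>6r$. Hence
\[
\sum_{t=0}^n\IP(|X_t|\leq2r)\leq C\,\frac{\#\B(3r)}{\#\B(r)}\sum_{y\in\Lambda\cap\B(6r)}u(y)\leq Cn\,\eps^{D-\kappa}\ln j .
\]
Inserting both estimates in \eqref{eq:ratio} gives $H(n,r)\geq c\eps^\kappa/\ln j$, and $\eps^\kappa=1/j$.
\end{proof}

\subsection*{Conclusion}

We restart the walk at the times $t_j=3R_{j-1}^2$. For $j\geq2$ we have $t_j\leq R_j^2$, so the event
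\[
E_j=\big\{|X_{t_j}^{-1}X_{t_j+t}|\leq r_j\text{ for some }t\in[R_j^2,2R_j^2]\big\}
\]
depends only on the steps with index in $(t_j,t_{j+1}]$. These events are independent, and $\sum_j\IP(E_j)=\infty$ by Lemma \ref{lem:hit}. So infinitely many of them occur, almost surely. On the other hand, by Lemma \ref{lem:conf},
\[
\IP(|X_{t_j}|>C_4r_j)\leq C_4\,t_jR_j^{-2}j^{2w_h}=3C_4\,j^{-2},
\]
which is summable. Thus a.s., for infinitely many $j$, there is $n\in[R_j^2,3R_j^2]$ with
\[
|X_n|\leq(C_4+1)r_j\leq(C_4+1)\sqrt n\,j^{-1/\kappa}.
\]
For such $n$ we have $\ln n\sim2\beta j\ln j$, hence $j\sim\ln n/(2\beta\ln\ln n)$. This is \eqref{eq:low}. \qed

\section{Proof of Theorem \ref{th:other}}\label{sec:other}

In this section $G$ is not virtually nilpotent. The following consequence of \eqref{eq:BGT} is the argument by which Gromov's theorem is derived in \cite{BGT}. The relevance of that work to small-ball estimates was pointed out in \cite{Hut}.

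\begin{lem}\label{lem:growth}
Let $K\geq2$, and let $U$ be a finite symmetric set containing $\B(I(K))$. Then $\#(U^5)>K\,\#U$.
\end{lem}

\begin{proof}
Suppose not, and take a maximal set $Y\subset U^4$ such that the sets $yU$, $y\in Y$, are disjoint. Then $\#Y\leq K$ and $U^4\subset YU^2$, so $U^2$ is a $K$-approximate subgroup. Hence $\B(I(K))$ meets at most $I(K)$ left cosets of some virtually nilpotent subgroup. The number of cosets met by $\B(s)$ increases strictly with the integer $s\geq0$, until all cosets are met. So this subgroup has finite index, a contradiction.
\end{proof}

\begin{lem}\label{lem:main}
There are $c,C$ such that, for all integers $j\geq1$, all $K\geq2$ and $I(K)\leq r\leq\sqrt n$,
\begin{equation}\label{eq:main}
H(n,r)\leq C\,\frac n{r^2}\Big(\exp\big(-c\,25^{-j}n/r^2\big)+K^{-j/2}\Big).
\end{equation}
\end{lem}

\begin{proof}
Suppose first that $N(\lambda_0)=0$ for some $\lambda_0>0$. Then $p_{\lambda_0}=0$, and \eqref{eq:V} gives $\|V\|\leq1/e$ for $\ell=\lceil2e/\lambda_0\rceil$. With $k=\lfloor n/\ell\rfloor$ we have $\tau\leq n$, and $\IP(X_{t+\tau}=g)\leq e^{-k}$ for all $t$ and $g$. Summing over $t\leq2n$ and $g\in\B(\sqrt n)$, we get
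\[
H(n,r)\leq3n\,e^{-k}(1+\#S)^{\sqrt n}\leq Ce^{-cn},
\]
which implies \eqref{eq:main}.

Suppose now that $N>0$ everywhere. Take
\[
\eta=5^{-j},\qquad\lambda=\Big(\frac\eta{4C_0r}\Big)^2\leq1,\qquad k=\big\lfloor\min(j\ln K,\ \lambda n/7)\big\rfloor .
\]
By Proposition \ref{prop:rho}(ii), $\B(I(K))\subset\B(r)\subset U(\eta/4)$. Since $U(\delta)^5\subset U(5\delta)$, Lemma \ref{lem:growth} applied to $U(\eta),U(5\eta),\dots,U(1/5)$ gives
\[
\#U(1)\geq K^j\,\#U(\eta)\geq e^k\,\#U(\eta).
\]
Hence $H(n,r)\leq C(n/r^2)e^{-k/2}$. This is Proposition \ref{prop:fast} if $k\geq1$, and it is trivial if $k=0$. It remains to note that $e^{-k/2}\leq e^{1/2}(e^{-\lambda n/14}+K^{-j/2})$.
\end{proof}

\subsection{Proof of claim (i)}

Take $K=25^{2(d+2)}$, so that $I(K)$ is a constant by \eqref{eq:BGT}. Assume that $r\geq I(K)$ and $u=\sqrt n/r\geq25$, and choose $j$ with $25^j\leq u<25^{j+1}$. Then \eqref{eq:main} gives
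\[
H(n,r)\leq Cu^2\big(e^{-cu}+(25/u)^{d+2}\big)\leq Cu^{-d}.
\]
After enlarging $C$, the bound $H(n,r)\leq Cu^{-d}$ also holds for $u<25$. It extends to $1\leq r<I(K)$ because $H$ is non-decreasing in $r$. Now \eqref{eq:o1} follows from \eqref{eq:dyadic}. The almost sure statement is derived exactly as \eqref{eq:up2}, with $\psi(t)=(\ln t)^{-\gamma}$ and $d>1/\gamma$ in place of $\kappa$. \qed

\subsection{Proof of claim (ii)}

With $\nu$ from \eqref{eq:Q} and $c$ from \eqref{eq:main}, put
\[
j=\lceil2\nu(q+2)\rceil,\qquad c'=\frac c2\,25^{-j},\qquad s_n=\Big(\frac{c'\,n}{(q+1)\ln\ln n}\Big)^{1/2}.
\]
For $n$ large and $s_n\leq r\leq\sqrt n$, take $K=(\ln r)^{1/\nu}\geq2$. Then $I(K)\leq r$ by \eqref{eq:Q}, and $K^{-j/2}\leq C(\ln n)^{-q-2}$. As $n/r^2\leq C\ln\ln n$, we obtain from \eqref{eq:main}
\begin{equation}\label{eq:last}
H(n,r)\leq Ce^{-c'n/r^2}+C(\ln n)^{-q-1}.
\end{equation}
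At $r=s_n$ the two terms are equal. So, by monotonicity in $r$, \eqref{eq:last} extends to all $1\leq r\leq\sqrt n$ and all $n\geq2$, with a larger $C$. Summing in \eqref{eq:dyadic} gives \eqref{eq:o2} with the constant $c'$, the case $r>\sqrt n$ being trivial.

Finally take $q=2$. Then $\IP(M(2^i)\leq s_{2^i})\leq Ci^{-2}$, so that a.s. $M(2^i)>s_{2^i}$ for all large $i$. For such $i$ and $2^i\leq n<2^{i+1}$,
\[
M(n)\geq M(2^i)>\Big(\frac{c'\,n}{6\ln\ln n}\Big)^{1/2}.
\]
This proves the last assertion of Theorem \ref{th:other}. \qed

\end{document}
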